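\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathcal D}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\newcommand{\uu}{\mathbf u_1}
\newcommand{\ur}{\underline r}
\newcommand{\eps}{\varepsilon}
\newcommand{\shock}{\Gamma_{shock}}
\newcommand{\wedgeB}{\Gamma_{wedge}}
\newcommand{\sym}{\Gamma_{sym}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\med}{median}

\begin{document}

\title[Regular Shock Reflection up to the Detachment Angle]
{Global Solutions of Regular Shock Reflection up to the Detachment Angle for Potential Flow with Shocks of Any Strength}
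\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the reflection of a plane shock by a symmetric wedge for polytropic potential flow. Von Neumann's detachment conjecture says that a global regular reflection exists whenever the two-shock pattern at the reflection point does. For strong incident shocks, this has been known only down to an undetermined critical angle, at which the reflected shock may reach the vertex of the wedge. We prove the conjecture for every adiabatic exponent $\gamma>1$ and every shock strength, the detachment angle included. The reflected shock is attached to the vertex exactly when a steady oblique shock can turn the flow behind the incident shock through the wedge angle. The solution is unique among flows with the regular reflection structure, without any convexity or monotonicity assumption, and it depends continuously on the wedge angle. The proof is carried out in the velocity plane, where each sonic arc becomes a point and the free boundary problem has a comparison principle.
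\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the regular reflection of a plane shock by a wedge. Such a reflection is possible only if a two-shock pattern exists at the point where the incident shock meets the wedge. The detachment conjecture, which goes back to von Neumann \cite{vN}, asserts that this algebraic condition also suffices for a global flow. For potential flow, Chen and Feldman \cite{CF1} constructed the global solution for wedge angles near $\pi/2$. In the monograph \cite{CF2} they reached all angles above the detachment angle, provided that the flow behind the incident shock is not supersonic. For stronger incident shocks, their construction stops at a critical angle, at which the reflected shock may hit the vertex; this is still the range recorded in \cite{CFGX}. Here we remove the restriction. We determine when the shock reaches the vertex, construct the solutions beyond that angle, and prove uniqueness and stability in the whole range.

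The density $\rho$ and the velocity potential $\Phi$ satisfy
\begin{equation}\label{euler}
\partial_t\rho+\divg(\rho\nabla\Phi)=0,\qquad
\partial_t\Phi+\tfrac12|\nabla\Phi|^2+h(\rho)=h(\rho_0).
\end{equation}
The incident shock separates state (0), at rest with density $\rho_0$, from state (1), with density $\rho_1>\rho_0$ and velocity $\uu=(u_1,0)$. We choose units in which the density and the sound speed of state (1) equal $1$. Then the enthalpy $h$, the sound speed $c$, the speed $u_1$, and the speed $\xi_0$ of the incident shock are given by
\[
h=\frac{\rho^{\gamma-1}-1}{\gamma-1},\qquad c^2=1+(\gamma-1)h,\qquad
u_1^2=-2h(\rho_0)\frac{1-\rho_0}{1+\rho_0},\qquad \xi_0=\frac{u_1}{1-\rho_0}.
\]

\medskip
{\bf Problem 1 (Initial-Boundary Value Problem).} {\it Solve \eqref{euler} outside the wedge $\{|x_2|\le x_1\tan\theta_w\}$, with zero normal velocity on the wedge, starting from state {\rm(1)} in $\{x_1<0\}$ and state {\rm(0)} in $\{x_1>0\}$.}

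\medskip
We look for symmetric solutions of the form $\Phi=t(\varphi(\xi)+\frac12|\xi|^2)$, where $\xi=\mathbf x/t$ ranges over
\[
\Lambda=\{\xi_2>0,\ \xi_2>\xi_1\tan\theta_w\}.
\]
The equations become
\begin{equation}\label{pf}
\divg(\rho D\varphi)+2\rho=0,\qquad h(\rho)+\varphi+\tfrac12|D\varphi|^2=h(\rho_0).
\end{equation}
They are elliptic where the flow is (pseudo-)subsonic, that is, where $|D\varphi|<c$. The two given states correspond to $\varphi_0=-\frac12|\xi|^2$ and $\varphi_1=\varphi_0+u_1(\xi_1-\xi_0)$.

\medskip
{\bf Problem 2 (Boundary Value Problem).} {\it Find $\varphi\in C^{0,1}_{loc}(\overline\Lambda)$, equal to $\min(\varphi_0,\varphi_1)$ outside a bounded set, such that the density defined by \eqref{pf} is positive and}
\[
\int_\Lambda(\rho D\varphi\cdot D\zeta-2\rho\zeta)\,d\xi=0\qquad\text{\it for all }\zeta\in C_c^\infty(\R^2).
\]

Let $P_0=(\xi_0,\xi_0\tan\theta_w)$ be the reflection point and $P_3=0$ the vertex. A {\it wall state} at a point $P$ of the wedge is a uniform state $\varphi_j$, with velocity parallel to the wedge, such that the line $\{\varphi_j=\varphi_1\}$ is a compressive shock through $P$ with state (1) upstream. We call it {\it state} (2) if $P=P_0$ and {\it state} (3) if $P=P_3$. There are at most two wall states at $P$; the one of least density is called {\it weak}. If $\varphi_j$ is supersonic at $P$, then its shock, its sonic circle, and the wedge bound a curvilinear triangle $\Delta_j$ with vertex $P$, and we denote the closed circular side of $\Delta_j$ by $K_j$. Otherwise we set $\Delta_j=\emptyset$ and $K_j=\{P\}$.

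Let $\Theta$ be the set of angles $\theta_w\in(0,\pi/2)$ for which state (2) exists. The {\it detachment angle} $\theta_w^d$ is the least angle with $[\theta_w^d,\pi/2)\subset\Theta$. State (3) is the state behind a steady oblique shock. Thus it exists if and only if $\theta_w\le\theta_w^a$, where $\theta_w^a$ is the largest deflection angle on the steady shock polar of state (1). We put $\theta_w^a=0$ if $u_1\le1$.

\begin{definition}\label{def}
A solution $\varphi$ of Problem 2 is a {\it regular reflection solution} if it has the following properties.
\begin{enumerate}
\item[(i)] There is a simple $C^1$ arc $\Gamma$, the reflected shock, from $P_0$ to a point $P_2\in\{\xi_1\le0,\ \xi_2=0\}$. It lies in $\Lambda\cap\{\xi_1<\xi_0\}$ except for its endpoints, and $\varphi=\min(\varphi_0,\varphi_1)$ outside the bounded component $\C$ of $\Lambda\setminus\Gamma$. If $P_2\ne P_3$, the solution is {\it detached} and we set $J=\{2\}$. If $P_2=P_3$, it is {\it attached} and we set $J=\{2,3\}$.
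\item[(ii)] $\varphi\in C^1(\overline\C)$, and for each $j\in J$ there is a state $(j)$ with $(\varphi,D\varphi)=(\varphi_j,D\varphi_j)$ on $\Delta_j\cup K_j\subset\overline\C$. The set $\Omega=\C\setminus\bigcup_{j\in J}\overline{\Delta_j}$ is a Jordan domain. Its boundary is the disjoint union of the sets $K_j$, an open arc $\shock\subset\Gamma$, an open segment $\wedgeB$ of the wedge, and, in the detached case, the closed segment $\sym=P_2P_3$.
\item[(iii)] $\varphi\in C^3(\Omega\cup\shock)$, and $|D\varphi|<c$ in $\overline\Omega\setminus\bigcup_{j\in J}K_j$.
\item[(iv)] The entropy condition $D\varphi_1\cdot\nu>D\varphi\cdot\nu>0$ holds on $\Gamma$, endpoints included, where $\nu$ is the normal pointing into $\C$.
\end{enumerate}
\end{definition}

\medskip
{\bf Main Theorem.} {\it Let $\gamma>1$ and $\rho_1>\rho_0>0$ be arbitrary.
\begin{enumerate}
\item[\rm(a)] A regular reflection solution exists if and only if $\theta_w\in\Theta$. In particular, it exists for every $\theta_w\in[\theta_w^d,\pi/2)$.
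\item[\rm(b)] The solution is unique. It is attached if and only if $\theta_w\le\theta_w^a$, and its wall states are the weak ones.
\item[\rm(c)] $\varphi$ is $C^\infty$ in $\overline\Omega$ away from $P_3$ and the sets $K_j$. The region $\C$ is convex, $\shock$ is a $C^\infty$ curve with nonvanishing curvature, and the velocity is an injective function on $\Omega$. In $\Omega$ we have $\rho>\rho_1$ and $\varphi_j<\varphi<\varphi_1$ for $j\in J$. If $K_j$ is an arc, then $|D(\varphi-\varphi_j)|\le C\dist(\cdot,K_j)$ in $\Omega$.
\item[\rm(d)] If $\theta_w^k\to\theta_w$ in $\Theta$, the solutions converge in $W^{1,1}_{loc}(\Lambda)$, with gradients uniformly bounded on bounded sets. As $\theta_w\to\pi/2$, they converge in the same sense to the normal reflection.
\end{enumerate}}

\medskip
The attached case does occur for an open set of data (Remark \ref{example}), so the restriction in \cite{CF2} cannot be removed within the class of detached solutions. By (c), our detached solutions with $\theta_w>\theta_w^d$ are admissible in the sense of \cite{CF2}; see \cite[Definition 3.1]{CFX2}. They therefore have the finer regularity stated in \cite[Theorem 3.1]{CFX2}, which contains that of \cite{CF1}. For the remaining solutions, we claim only the regularity in Definition \ref{def} and (c).

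There are three main difficulties in the $\xi$--plane. The equation degenerates on the sonic arcs, where both $\varphi$ and $D\varphi$ are prescribed. The ellipticity has to be controlled up to the free boundary. Finally, the domain changes its type when a sonic arc shrinks to a point or the shock reaches the vertex. We deal with them by taking the velocity as the independent variable. Each set $K_j$ then becomes a corner of a fixed triangle, and the supersonic and subsonic reflections lead to the same problem. The function $s=\int dh/c$ satisfies an equation of prescribed mean curvature for a spacelike graph, and $|Ds|$ is the pseudo-Mach number. The curvature has a sign, which gives the ellipticity, and it is monotone in $s$, which gives the uniqueness. We solve this problem by a fixed point argument, in which a source term drives the free boundary into the corners. We then prove that the solution can be transformed back, and the sonic arcs reappear as the cluster sets of its gradient.

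Besides \cite{CF1,CF2}, the closest earlier works are the following. Elling \cite{E1} constructed supersonic regular reflections for a range of parameters, and Bae-Chen-Feldman \cite{BCF1} found the optimal regularity at the sonic arc. Chen-Feldman-Xiang \cite{CFX1} proved that the shocks of admissible solutions are convex. In \cite{CFX2} they presented uniqueness and stability above the critical angle, in the class of solutions with convex shocks and weak state (2), by a continuation from the normal reflection. Elling \cite{E2} excluded strong reflections in a number of cases. Configurations with two wall states were constructed for supersonic flow onto a ramp by Elling-Liu \cite{EL2} and Bae-Chen-Feldman \cite{BCF2}, and for a four-shock Riemann problem by Chen-Cliffe-Huang-Liu-Wang \cite{CCHLW}. The latter have the same shape as our attached solutions; they are obtained there when both wall states come from incident shocks and both angles are strictly short of detachment. The proof of the Main Theorem uses none of these results.

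Several of our tools have precedents. The hodograph form of \eqref{pf} is the classical double wave equation, used in the hyperbolic regime by Li-Zheng \cite{LZ}, among others. The cutoff of the ellipticity and its later removal follow the strategy of \cite{CF1}. Lemma \ref{mach} is a velocity-plane version of the ellipticity principle of Elling-Liu \cite{EL1,EL2}. For steady bow shocks, Elling \cite{E3} has recently proved injectivity of the velocity from the level sets of the flow angle, and has constructed flows in a hodograph plane.

The paper is arranged as follows. In \S2 we fix the coordinates and derive the shock relations, and in \S3 we describe the wall states. In \S4 we reformulate the problem in the velocity plane and prove uniqueness. In \S5 we solve an approximate problem by iteration. Its cutoffs are removed in \S6, and we pass to the limit in \S7. In \S8 we return to the physical plane, and \S9 completes the proof of the Main Theorem. The linear estimates are proved in the Appendix.

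\section{Self-Similar Solutions and the Shock Relations}

Unless stated otherwise, $C$ denotes a positive constant depending only on the data $(\gamma,\rho_0,\theta_w)$.

\subsection{Coordinates}
Set
\[
n=(\sin\theta_w,-\cos\theta_w),\quad \tau=(\cos\theta_w,\sin\theta_w),\quad
\sigma=\tfrac\pi2-\theta_w,\quad d=u_1\sin\theta_w,
\]
and write $e=e_\theta=n\cos\theta+\tau\sin\theta$ and $e^\perp=\partial_\theta e$. Thus $\uu=u_1e_\sigma$. We use the variables
\[
Y=\uu-\xi,\qquad \phi=\varphi_1-\varphi,\qquad p=D_\xi\phi=re_\theta .
\]
The components $Y=(Y_n,Y_\tau)$ and $p=(p_n,t)$ refer to the basis $(n,\tau)$; time will not appear again. Sets in the $\xi$--plane are identified with their images in the $Y$--plane. The fluid velocity is $\uu-p$, and
\begin{equation}\label{bern}
D\varphi=Y-p,\qquad h=\phi+Y\cdot p-\tfrac12r^2 .
\end{equation}
For smooth solutions, \eqref{pf} is equivalent to
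\begin{equation}\label{nondiv}
(c^2I-D\varphi\otimes D\varphi):D^2\phi=0 .
\end{equation}
The wedge lies on the line $Y_n=d$. The slip condition reads $p_n=d$ on the wedge and $p\cdot e_\sigma^\perp=0$ on the symmetry line. The points $P_0$ and $P_3$ are $Y=(d,y_2)$ and $Y=(d,y_3)$, where
\[
y_2=u_1\cos\theta_w-\xi_0/\cos\theta_w<0,\qquad y_3=d\tan\sigma>0 .
\]

\subsection{Shocks with state (1) upstream}
At a point of such a shock, $\phi=0$ and $p=re$, where $e$ is the normal pointing downstream and $r>0$. The normal pseudo-velocities $U=Y\cdot e$ and $q=U-r$ satisfy $\rho q=U$ and $2h=U^2-q^2$. Hence
\[
r^2=2h\,\frac{\rho-1}{\rho+1},\qquad q^2=\frac{2h}{\rho^2-1}.
\]
The first relation defines $\rho=1+r+O(r^2)$ as a smooth increasing function of $r\in[0,\infty)$. Introduce
\[
s=\int_0^h\frac{dh}{c},
\]
and denote by $U(r)$, $q(r)$, $\hat h(r)$, $\hat c(r)$, $S(r)$, and $M(r)$ the corresponding values of $U$, $q$, $h$, $c$, $s$, and $q/c$. The Rankine-Hugoniot and entropy conditions are then equivalent to
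\begin{equation}\label{RH}
\phi=0,\qquad r>0,\qquad Y\cdot p=rU(r).
\end{equation}
Note that $rU=\hat h+\frac12r^2=r^2+rq$.

\begin{lemma}\label{hug}
For $r>0$,
\[
0<M<\rho^{-1/2},\qquad \hat c\,(S'-M)=rU'>0,\qquad MS'<1,\qquad \hat h''>0 .
\]
Moreover, $S'=1+O(r^2)$ as $r\to0$.
\end{lemma}

\begin{proof}
We omit the hats. Since $h\le c^2\ln\rho$ and $2\ln\rho<\rho-1/\rho$, we have $M^2<1/\rho$. Differentiating the shock relations gives
\[
U'=\frac{U(c^2-q^2)}{r(c^2+qU)},\qquad q'=\frac{q(c^2-U^2)}{r(c^2+qU)},\qquad
cS'=h'=q+rU'=\frac{c^2(U+q)}{c^2+qU}.
\]
Therefore
\[
1-MS'=\frac{c^2-q^2}{c^2+qU}>0,\qquad 1-S'=\frac{(c-q)(c-U)}{c^2+qU}=O(r^2).
\]
The last expression for $h'$ is strictly increasing in $c$. Its partial derivatives in $U$ and $q$ have the signs of $c^2-q^2$ and $c^2-U^2$, which are the signs of $U'$ and $q'$. Thus $h''>0$.
\end{proof}

\subsection{Elliptic equations in the plane}
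Let $u\in C^3$ solve $A:D^2u=0$ in a planar domain, where $A\in C^1$ is positive definite. We use the following classical facts. The first two hold up to any $C^2$ boundary arc up to which these hypotheses hold.

\begin{enumerate}
\item[(F1)] $|D^2u|^2\le-C\det D^2u$, with $C$ depending on the ellipticity. Hence $|D^2u|\le C|D^2u\,z|$ for every unit vector $z$.
\item[(F2)] Each directional derivative of $u$ satisfies an equation $A:D^2w+\mathbf b\cdot Dw=0$ with locally bounded $\mathbf b$. So does $w=u(p)-p\cdot Du(p)$ for $p\ne0$. Indeed, differentiating the equation gives $|A:D^2w|\le C|D^2u|$, and (F1) applies. These functions therefore obey the strong maximum principle and Hopf's lemma.
\item[(F3)] If $u$ is analytic and not affine, then at each point the difference between $u$ and its tangent plane begins with a homogeneous polynomial of degree $l\ge2$, which is harmonic after a linear change of variables. Hence $Du$ is an open discrete map of local degree $1-l<0$.
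\item[(F4)] If $Du$ is constant on a boundary arc as above, then $u$ is affine, by uniqueness for the Cauchy problem.
\end{enumerate}

Solutions of \eqref{nondiv}, and of \eqref{Heq} below, are analytic where the equation is elliptic. By even reflection, they are also analytic up to straight boundaries with the slip condition.

\section{The von Neumann Criterion and the Wall States}

A wall state has $p=(d,t)$. By \eqref{RH}, its shock passes through $Y=(d,y)$ if and only if
\begin{equation}\label{polar}
G(t)=yt,\qquad\text{where }G(t):=rU(r)-d^2,\quad r=\sqrt{d^2+t^2}.
\end{equation}
The function $G$ is even, $G>t^2$, and $G''>1$ by Lemma \ref{hug}; this is the known convexity of the shock polar (cf.\ \cite{E1}). With $t=d\tan\theta$, we have
\begin{equation}\label{Gt}
G-tG'=r\hat c\,(M-S'\sin^2\theta).
\end{equation}
For $t\ge0$, this function decreases from a positive value to $-\infty$. Let $t_*=d\tan\theta_*$ be its zero and set $y_*=G'(t_*)$. Then \eqref{polar} is solvable if and only if $|y|\ge y_*$. All roots lie between $0$ and $y$, and the weak root is the only one with $|t|\le t_*$. Thus
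\[
\theta_w\in\Theta\iff|y_2|\ge y_*,\qquad\qquad\theta_w\le\theta_w^a\iff y_3\ge y_*.
\]
We write $p_j=(d,t_j)=r_je_{\theta_j}$ for the value of $p$ in state $(j)$, so that $\theta_2<0<\theta_3$. In the detached case, we set $p_3=\uu$, $t_3=y_3$, $r_3=u_1$, and $\theta_3=\sigma$.

Let $c_2=\hat c(r_2)$. The sonic circle of state (2) is $\{Y=p_2+c_2e_\omega\}$, and on this circle
\begin{equation}\label{phi2}
\phi_2:=\varphi_1-\varphi_2=r_2U(r_2)-p_2\cdot Y=r_2c_2\big(M(r_2)-\cos(\omega-\theta_2)\big).
\end{equation}
State (2) is supersonic at $P_0$ if and only if $M(r_2)>|\sin\theta_2|$. In that case
\begin{equation}\label{arc}
K_2=\{p_2+c_2e_\omega:\ -\pi/2\le\omega\le\theta_2-\arccos M(r_2)\}.
\end{equation}
The formulas for state (3) are the mirror images of these.

In polar coordinates, the line $p_n=d$ is $r=W(\theta)$, where we set
\[
W(\theta)=d/\cos\theta,\qquad B(\theta)=U(W(\theta)),\qquad Z(\theta)=Be+B'e^\perp .
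\]
The vector $Z$ is the gradient of the homogeneous function $rB(\theta)$, which equals $d^2+G(t)$ on that line. Hence
\begin{equation}\label{Z}
Z(\theta)=\big(d+(G-tG')/d,\ G'\big),\qquad t=d\tan\theta.
\end{equation}
Also $B'=\hat c(S'-M)\tan\theta$. For $|\theta|\le\theta_*$, \eqref{Gt} gives $(S'-M)\tan^2\theta\le M$, so that
\begin{equation}\label{Zsub}
\hat c^{-2}|Z-We|^2=M^2+(S'-M)^2\tan^2\theta\le MS'<1\qquad\text{at }r=W(\theta).
\end{equation}

\begin{remark}\label{example}
Let $1<\gamma\le4/3$ and $\theta_w=\pi/4$, so that $|y_2|>y_3=d$. At $t=d/2$ we have $r^2=5u_1^2/8$, which tends to $5/(4(\gamma-1))$ as $\rho_0\to0$. Since $6^{\gamma-1}<15/8$, this limit exceeds the value of $r^2$ at $\rho=6$. For small $\rho_0$ we therefore have $q<r/5$ and $G(t)=t^2+rq<y_3t$. Thus $|y_2|>y_3>y_*$, and all nearby data lead to attached solutions.
\end{remark}

\section{Reformulation in the Velocity Plane}

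\subsection{The equation and the boundary conditions}
Suppose that $Y\mapsto p$ is a diffeomorphism, and regard $H=\phi+Y\cdot p$ as a function of $p$. For functions of $p$, the symbol $D$ denotes the gradient in $p$. By \eqref{bern},
\begin{equation}\label{leg}
Y=DH,\qquad \phi=H-p\cdot DH,\qquad h=H-\tfrac12r^2,\qquad c\,Ds=Y-p .
\end{equation}
In particular, $L:=|Ds|$ is the pseudo-Mach number. Since $D^2H=-(D_\xi^2\phi)^{-1}$, equation \eqref{nondiv} is equivalent to
\begin{equation}\label{Heq}
A(Ds):D^2H=0,\qquad A(P)=(1-|P|^2)I+P\otimes P .
\end{equation}
We have $D^2H=cD^2s+\frac{dc}{ds}Ds\otimes Ds+I$ and $\frac{dc}{ds}=\frac{\gamma-1}2$. For $L<1$, \eqref{Heq} can thus be written as
\begin{equation}\label{mc}
-\divg\frac{Ds}{\sqrt{1-L^2}}=\frac{2+\frac{\gamma-3}2L^2}{c\,(1-L^2)^{3/2}}.
\end{equation}
The right-hand side is positive and strictly decreasing in $s$. From now on, whenever a function $H(p)$ is given, we define $\phi$, $h$, $c$, $s$, and $L$ through \eqref{leg}.

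Let $\theta_w\in\Theta$. Take $J=\{2,3\}$ if $y_3\ge y_*$ and $J=\{2\}$ otherwise, and let $p_j$, $j\in J$, be the weak states. Let $\T$ be the closed triangle with vertices $0,p_2,p_3$. For a function $R(\theta)$, set
\[
\D=\{re_\theta:\ \theta_2<\theta<\theta_3,\ R(\theta)<r<W(\theta)\},\qquad
\D^*=\overline\D\setminus\{p_j:j\in J\}.
\]
Denote by $\Sigma_s$, $\Sigma_w$, and $\Sigma_3$ the relatively open parts of $\partial\D$ on $\{r=R\}$, $\{r=W\}$, and $\{\theta=\theta_3\}$.

\medskip
{\bf Problem 3 (Free Boundary Problem).} {\it Find a continuous function $R$ on $[\theta_2,\theta_3]$ with $0<R\le W$, where $R=W$ exactly at the points $\theta_j$, $j\in J$, and a function $H\in C(\overline\D)\cap C^1(\D^*)\cap C^2(\D)$ satisfying \eqref{Heq} in $\D$, such that}
\begin{align}
&c>0,\quad L<1,\quad\phi\ge0&&\text{\it in }\D^*,\label{H1}\\
&H=rU(r),\quad\phi=0&&\text{\it on }\Sigma_s,\label{H2}\\
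&H_n=d\ \ \text{\it on }\Sigma_w,\qquad H_\theta=0&&\text{\it on }\Sigma_3 .\label{H3}
\end{align}

In the attached case $\Sigma_3$ is empty. Conditions \eqref{H3} say that the normal derivative of $s$ vanishes.

We denote by $\beta(\theta)$ the value of $H/r$ on $\Sigma_s$, and we always extend $H$ by
\begin{equation}\label{ext}
H=r\beta(\theta)\qquad\text{for }r\le R(\theta).
\end{equation}
Then $\phi=0$ for $r\le R$. Since $\partial_r(H/r)=-\phi/r^2$, the inequality $\phi\ge0$ implies $H\le r\beta$. Moreover,
\begin{equation}\label{sr}
s_r=m(r,H/r)-\frac{\phi}{rc},\qquad\text{where }m(r,z)=\frac{z-r}{c}\Big|_{h=rz-r^2/2}.
\end{equation}
We have $m(r,U(r))=M(r)$, and $m$ is strictly increasing in $z$. For $z\le r$ this holds because $c$ is nondecreasing in $h$, and for $z>r$ because $c^3m_z=1+\frac{\gamma-1}2rz$.

\subsection{The comparison argument}

\begin{proposition}\label{uniq}
Problem {\rm3} has at most one solution.
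\end{proposition}

\begin{proof}
Let $(R^i,H^i)$, $i=1,2$, be two solutions, extended to $\T$. Suppose that $s^1-s^2$ has a positive maximum $k_0$, attained on the compact set $E$. The two functions agree at the origin and on the rays $\theta=\theta_j$, $j\in J$, so $E$ avoids these.

Let $re_\theta\in E$, so that $H^1>H^2$ at this point. If $r\le R^1(\theta)$, then \eqref{sr} gives
\[
s^1_r=m(r,H^1/r)>m(r,H^2/r)\ge s^2_r .
\]
This is impossible at a maximum with $r<W(\theta)$. Hence $r>R^1(\theta)$. Then $H^2<H^1\le r\beta^1<rU(r)$, which by \eqref{ext} forces $r>R^2(\theta)$.

Thus $E$ lies away from both free boundaries. By \eqref{H3}, $Ds^1=Ds^2$ at every point of $E$, including its points on $\partial\T$. The right-hand sides $F^i$ of \eqref{mc} therefore satisfy $F^1<F^2$ near $E$. Test the difference of the two equations with $w=(s^1-s^2-k)^+$, where $k<k_0$ is close to $k_0$. The boundary terms vanish, and the map $P\mapsto P/\sqrt{1-|P|^2}$ is monotone. Hence $0\le\int(F^1-F^2)w<0$, a contradiction.

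By symmetry, $H^1=H^2$ on $\T$. Then $\beta^1=\beta^2$ and $R^1=R^2$.
\end{proof}

\subsection{Every regular reflection solution can be transformed}

\begin{proposition}\label{transf}
Let $\varphi$ be a regular reflection solution. Then its wall states are weak, and it is attached if and only if $y_3\ge y_*$. The map $Y\mapsto p$ is a diffeomorphism of $\Omega$, and $H=\phi+Y\cdot p$ solves Problem {\rm3}.
\end{proposition}

\begin{proof}
Until Step 4, the symbols $J$, $p_j$, and $\theta_j$ refer to the given solution. In the detached case, we write $K_3=\sym$ in this proof. Since $p(P_0)=p_2\ne p_3=p(P_3)$, the function $\phi$ is not affine in $\Omega$.

{\it Step 1.} On $\Gamma$, the vector $p$ is a positive multiple of $\nu$, and on the wedge $p_n=d>0$. The interior angle of $\C$ at $P_0$ is $|\theta_2|$. In the attached case, the angle at $P_3$ is $\theta_3$. In the detached case, the angles at $P_2$ and $P_3$ are $\pi/2$ and $\pi-\theta_w$. By the theorem of turning tangents, the argument of $p$ changes by $\theta_3-\theta_2$ along $\Gamma$. It changes by $\theta_2-\theta_3$ along the wedge from $P_3$ to $P_0$.

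Hence $p$ has winding number zero along the boundary of $\C$ in the attached case, and along the boundary of $\C$ doubled across $\sym$ in the detached case. By (F3), $p$ has no zeros in $\overline\C$. Its argument $\theta$ is thus a continuous function on $\overline\Omega$, equal to $\theta_j$ on $K_j$ for $j=2,3$. Furthermore, $\phi$ has no critical point, and it has no minimum on the wedge, where $p_n>0$. Its minimum is therefore attained on $\Gamma$, so $\phi\ge0$.

{\it Step 2.} We claim that $\theta$ has no local extremum, relative to $\overline\Omega$, at a point $X\in\Omega\cup\shock\cup\wedgeB$. Otherwise the directional derivative $p\cdot e^\perp_{\theta(X)}$ of $\phi$ has a local extremum at $X$. For $X\in\Omega$ this contradicts (F3). If $X$ is on the boundary, the tangential derivative of $\theta$ vanishes at $X$. So does that of $r$, because $r=W(\theta)$ on $\wedgeB$, while $U(r)=Y\cdot e_\theta$ on $\shock$, with $e_\theta$ normal to $\shock$. By (F1), $D^2\phi(X)=0$, which contradicts Hopf's lemma.

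It follows that $\theta_2\le\theta\le\theta_3$. For $k\in(\theta_2,\theta_3)$, every component of $\{\theta>k\}$ in $\overline\Omega$ meets $K_3$, and every component of $\{\theta<k\}$ meets $K_2$. Suppose that $X$ precedes $X'$ on $\shock$, counted from $K_2$, and that $\theta(X)>k>\theta(X')$. Then disjoint arcs in $\overline\Omega$ would join $X$ to $K_3$ and $X'$ to $K_2$, which is impossible. Thus $\theta$ is nondecreasing along $\shock$. If it were constant on a subarc, so would be $p$, contrary to (F4). Hence $\C$ is convex, and $p$ maps $\overline\shock$ bijectively onto a curve $r=R(\theta)$, $\theta_2\le\theta\le\theta_3$. On this interval, $U(R(\theta))$ is the support function of $\C$ in the $Y$--plane.

{\it Step 3.} The rest of $\partial\Omega$ is mapped into the line $p_n=d$ and, in the detached case, the line $\R e_\sigma$. Consider points off these lines and off the curve $r=R$. The winding number of $p(\partial\Omega)$ about such a point is $-1$ in $\D$, is $+1$ in $\{\theta_2<\theta<\theta_3,\ W<r<R\}$, and is $0$ elsewhere. By (F3), we conclude that $R\le W$, that $p(\Omega)=\D$, and that each point of $\D$ has exactly one preimage, at which $\det D^2\phi\ne0$.

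The set $\D$ is connected, and $\overline\D=p(\overline\Omega)$ contains the whole curve $r=R$. Hence $R<W$ on $(\theta_2,\theta_3)$. In the detached case also $R(\sigma)<W(\sigma)$, since $p$ is not constant on $\sym$ by (F4). Thus $\D$ is a Jordan domain. The preimage of a point of $\partial\D$ is the cluster set of the inverse map at that point, so it is a connected subset of $\partial\Omega$. By (F4), it is a single point, except over $p_j$, $j\in J$. Therefore $H\in C^1(\D^*)$. As $H$ is constant on $K_j$ for $j\in J$, also $H\in C(\overline\D)$. Conditions \eqref{H1}--\eqref{H3} follow from Definition \ref{def}, Step 1, and \eqref{RH}.

{\it Step 4.} Since $P_0,P_3\in\overline\C$, we have $(d,y_j)\cdot e_\theta\le U(R(\theta))<B(\theta)$ for $\theta\in(\theta_2,\theta_3)$ and $j=2,3$. This means that $y_jt<G(t)$ on $(t_2,t_3)$. Hence $t_j$ is the weak root of \eqref{polar} for $j\in J$. In the detached case $t_3=y_3$, so the equation $G(t)=y_3t$ has no root, and $y_3<y_*$.
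\end{proof}

\section{Iteration Scheme}

In \S5--\S7 we solve Problem 3 for a fixed $\theta_w\in\Theta$.

\subsection{Choice of the constants}
Let $\bar r=\max(r_2,r_3)$ and $\bar c=\hat c(\bar r)$. Fix $\kappa>0$ with $3\kappa<1/\bar c$ and $\kappa\bar r<1/2$, and set
\[
\mu(r)=(1+r^2/\ell^2)^{-1/2}-\kappa r .
\]
Since $S'>0$ and $S'=1+O(r^2)$, we can fix $\ell>0$ so small that
\begin{equation}\label{mu1}
\mu<S'\ \text{ on }(0,\bar r],\qquad\mu<0\ \text{ on }[d,\bar r].
\end{equation}
Since $M\le1-r/2+O(r^2)$ and $\kappa<1/3$, we can then fix $\ur\in(0,d/2)$ with
\begin{equation}\label{mu2}
\mu(\ur)>M(\ur).
\end{equation}

\subsection{The cutoffs and the source term}
Let $\eta>0$ be small and let $\eps\in(0,1/4)$. For $h<0$, redefine $c(h)$ so that it is smooth, nondecreasing, and at least $1/2$, and redefine $s$ accordingly. Formula \eqref{sr} and the monotonicity of $m$ are unaffected. Choose a smooth function $a(L)$ with $a=1-L^2$ when $1-L^2\ge2\eps$, and $\max(\eps,1-L^2)\le a\le2\eps$ otherwise. Let $A_\eps(P)$ be the symmetric matrix with eigenvalue $1$ in the direction of $P$ and eigenvalue $a(|P|)$ in the orthogonal direction. It is smooth in $P$, and it equals $A(P)$ when $1-|P|^2\ge2\eps$.

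Move each $\theta_j$, $j\in J$, by $\eta$ towards $0$, and call the result $\theta_j^\eta$. In the detached case let $\theta_3^\eta=\sigma$. Until we pass to the limit in \S7, $\theta$ ranges over $[\theta_2^\eta,\theta_3^\eta]$. The domain $\D$ is then a curvilinear quadrilateral, bounded by $\Sigma_s$, $\Sigma_w$, and two radial sides $\Sigma_2,\Sigma_3$. We call the endpoints of $\Sigma_w$ the {\it wall corners}. For $j\in J$, let $I_j$ be the part of this interval where $|\theta-\theta_j^\eta|\le2\eta$. Fix a smooth function $\zeta_j\ge0$, supported in $I_j$ and equal to $1$ where $|\theta-\theta_j^\eta|\le\eta$. The approximate problem is
\begin{align}
&A_\eps(Ds):\Big(D^2H+\frac{g(\theta)}r\,e^\perp\otimes e^\perp\Big)=0\qquad\text{in }\D,\label{a1}\\
&\phi=0\ \text{ on }\Sigma_s,\qquad H_n=d\ \text{ on }\Sigma_w,\qquad H_\theta=0\ \text{ on }\Sigma_2\cup\Sigma_3,\label{a2}\\
&U(R)=\med\{U(\ur),\ \beta,\ U(W-\eta^3)\},\label{a3}\\
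&g=\eta^{-3}\sum_{j\in J}(\lambda_j-\eta)^+\zeta_j,\qquad\lambda_j=\min_{I_j}(W-R).\label{a4}
\end{align}
The source $g$ acts near $\theta_j$ only as long as the free boundary stays away from $p_j$.

\subsection{The iteration map and its fixed point}

\begin{proposition}\label{fixed}
Problem \eqref{a1}--\eqref{a4} has a solution with $R$ Lipschitz, $H\in C^{1,\alpha}(\overline\D)\cap W^{2,2}(\D)$ for some $\alpha>0$, and $\phi\ge0$. It is smooth in $\D\cup\Sigma_w\cup\Sigma_2\cup\Sigma_3$.
\end{proposition}

\begin{proof}
Let $\T'=\{\theta_2^\eta\le\theta\le\theta_3^\eta,\ \ur\le r\le W\}$. Given $\tilde H\in C^1(\T')$, define $R$ and $g$ by \eqref{a3}--\eqref{a4} with $\tilde H(\ur e_\theta)/\ur$ in place of $\beta$. By Theorem \ref{lin}, the linear problem \eqref{a1}--\eqref{a2} with the matrix $A_\eps(D\tilde s)$ has a unique solution $H$. Extend it to $\T'$ by \eqref{ext}. Since $\partial_r(H/r)=0$ on $\Sigma_s$, we have
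\begin{equation}\label{betap}
DH=\beta e+\beta'e^\perp\qquad\text{on }\Sigma_s .
\end{equation}
Thus the extension is $C^1$, and its gradient is constant along rays for $r\le R$.

Theorem \ref{lin} gives $\|H\|_{C^1(\T')}\le N$ with $N$ independent of $\tilde H$. On the closed ball of radius $N$ in $C^1(\T')$, the functions $R$ are uniformly Lipschitz, so the functions $H$ are bounded in $C^{1,\alpha}(\T')$ and in $W^{2,2}(\D)$. If $\tilde H_k\to\tilde H$ in this ball, then the corresponding $R$, $g$, and coefficients converge uniformly. Every limit point of the $H_k$ then solves the linear problem for $\tilde H$, and so equals $H$. Hence $\tilde H\mapsto H$ is a continuous compact map of the ball into itself. The Schauder Fixed Point Theorem gives a solution, and standard elliptic regularity gives its smoothness.
\end{proof}

In terms of $s$, equation \eqref{a1} reads
\begin{equation}\label{seq}
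A_\eps(Ds):D^2s+f=0,\qquad
f=\frac1c\Big(1+a(L)+\frac{dc}{ds}L^2+\frac gr\,e^\perp\cdot A_\eps(Ds)e^\perp\Big)\ge\frac1c .
\end{equation}
The normal derivative of $s$ vanishes on the three straight sides, and $Ds=0$ at the wall corners. We shall use the following remark several times. If a $C^2$ function has an extremum at an interior point of a straight side, and its normal derivative vanishes there, then its gradient vanishes and its Hessian is semidefinite, just as at an interior extremum.

\section{Removal of the Cutoffs}

Let $(R,H)$ be given by Proposition \ref{fixed}. The smallness required of $\eta$ below does not depend on $\eps$.

\subsection{The cutoffs on the free boundary}

\begin{lemma}\label{upper}
For small $\eta$, we have $\beta<U(W-\eta^3)$. For each $\theta_0\in[\theta_2,\theta_3]\setminus\{\theta_j:j\in J\}$, the difference $B(\theta_0)-\beta(\theta_0)$ has a positive lower bound independent of $\eps$ and of small $\eta$.
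\end{lemma}

\begin{proof}
{\it Step 1. The barrier.} In the attached case, let $\bar\theta=\theta_3$ and $\bar B=B$. In the detached case, fix $\bar\theta\in(0,\min(\sigma,\theta_*))$ with $Z(\bar\theta)\cdot e_\sigma^\perp>0$. Any $\bar\theta$ near the upper end of this interval will do, since
\[
Z(\sigma)\cdot e_\sigma^\perp=B'(\sigma)>0,\qquad Z(\theta_*)\cdot e_\sigma^\perp=(y_*-y_3)\cos\sigma>0 .
\]
Then let $\bar B=B$ for $\theta\le\bar\theta$ and $\bar B=Z(\bar\theta)\cdot e_\theta$ for $\theta>\bar\theta$. The function $\bar B$ is $C^1$, and $\bar B<B$ for $\theta>\bar\theta$ because $G$ is strictly convex. With $\delta=\eta$, set
\[
\bar H=r\big(\bar B(\theta)-\delta^2\big)+\chi(d-p_n),\qquad \chi(z)=\delta^{7/2}\big(1-\exp(-z/\delta^2)\big).
\]
We claim that $H<\bar H$ in $\overline\D$. Suppose instead that $H-\bar H$ has a nonnegative maximum at $X=re_\theta$.

{\it Step 2. Boundary points.} If $X\in\overline{\Sigma_s}$, then $r\partial_r(H-\bar H)=H-\bar H+\chi+p_n\chi'>0$ at $X$, which is impossible. The zeros $\pm t_*$ of $G-tG'$ are simple, and $|\theta_j^\eta|\le\theta_*-\eta$ for $j\in J$. Hence \eqref{Z} gives
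\[
\bar H_n\ge d+\eta/C-2\delta^{3/2}>d\qquad\text{on }\overline{\Sigma_w}.
\]
On $\overline{\Sigma_2}$ and $\overline{\Sigma_3}$, the outer normal derivatives of $\bar H$ are $-\bar B'(\theta_2^\eta)+O(\delta^{3/2})$ and $\bar B'(\theta_3^\eta)+O(\delta^{3/2})$, and both are positive. So $X$ is neither on a straight side nor at a wall corner.

{\it Step 3. Interior points.} We now have $DH=D\bar H$ and $D^2H\le D^2\bar H$ at $X$; if $\theta=\bar\theta$, we replace $\bar B$ here by its majorant $B$. If $\theta>\bar\theta$, then $g(\theta)=0$, while $D^2\bar H=\chi''n\otimes n-\delta^2r^{-1}e^\perp\otimes e^\perp$ is negative definite. This contradicts \eqref{a1}.

Let $\theta\le\bar\theta$. Then $\beta(\theta)\ge H/r\ge B(\theta)-\delta^2$, so $W(\theta)-R(\theta)\le C\delta^2$ by \eqref{a3}. By \eqref{a4}, $g(\theta)=0$. Moreover $d-p_n\le C\delta^2$, so that $\chi''\le-\delta^{-1/2}/C$ at $X$. At this point
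\[
DH-p=Z-We+O(\delta^{3/2}),\qquad h\ge\hat h(W)-C\delta^2 .
\]
By \eqref{Zsub}, $1-L^2\ge1/C$, and so $A_\eps(Ds)\ge I/C$ at $X$. Consequently,
\[
0=A_\eps:D^2H\le A_\eps:D^2\bar H\le C-\delta^{-1/2}/C<0
\]
for small $\delta$. This proves the claim. On $\Sigma_s$ it gives $\beta<\bar B-\eta^2/2$, which implies the first assertion, and the second one for $\theta_0>\bar\theta$.

{\it Step 4.} It remains to consider $\theta_0\in(\theta_2,\min(\theta_3,\theta_*))$. Now fix a small $\delta$ independent of $\eta$, and compare $H$ with
\[
\bar H=r\big(B(\theta)+\delta(\theta-\theta_0)^2-\delta^2\big)+\chi(d-p_n)
\qquad\text{in }\overline\D\cap\{|\theta-\theta_0|\le2\sqrt\delta\}.
\]
For small $\eta$, $g=0$ in this set. On its radial sides $H\le r\beta\le rB<\bar H$. On $\Sigma_w$ we have $\bar H_n>d$, since $Z_n(\theta_0)>d$. A nonnegative maximum of $H-\bar H$ on $\Sigma_s$ or in the interior is excluded exactly as in Steps 2--3. Hence $\beta(\theta_0)<B(\theta_0)-\delta^2/2$.
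\end{proof}

By Lemma \ref{upper} and \eqref{a3}, $\beta\le U(R)$, with equality wherever $R>\ur$. Hence
\begin{equation}\label{below}
H\le rU(r),\qquad s\le S(r),\qquad c\le\bar c,\qquad f\ge1/\bar c\qquad\text{in }\overline\D .
\end{equation}

\begin{lemma}\label{lower}
We have $R>\ur$ and $\beta=U(R)$. Moreover, $s\ge S(\ur)>0$ in $\overline\D$.
\end{lemma}

\begin{proof}
The function $\mu_0=\mu+\kappa r$ satisfies $\mu_0'+(\mu_0-\mu_0^3)/r=0$. Since $-1/2<\mu<1$, we have $a(|\mu|)\mu\ge\mu-\mu^3\ge\mu_0-\mu_0^3-2\kappa r$. Therefore the radial function $\underline s=\int_0^r\mu$ satisfies
\[
A_\eps(D\underline s):D^2\underline s=\mu'+a(|\mu|)\mu/r\ge-3\kappa>-f .
\]
By \eqref{seq}, $s-\underline s$ has no minimum in $\D\cup\Sigma_2\cup\Sigma_3$. On $\overline{\Sigma_w}$ we have $\mu<0$. Thus $\partial_n(s-\underline s)>0$ on $\Sigma_w$, and $\partial_r(s-\underline s)>0$ at the wall corners, so there is no minimum there either.

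The minimum is therefore attained at a point of $\overline{\Sigma_s}$, of radius $R^*$ say. At this point, $\mu(R^*)\le s_r\le M(R^*)$ by \eqref{sr}. By \eqref{mu2}, $R^*>\ur$, and so the minimum equals $(S-\underline s)(R^*)$. At a point with $R=\ur$, \eqref{below} and \eqref{mu1} would give
\[
s-\underline s\le(S-\underline s)(\ur)<(S-\underline s)(R^*),
\]
which is impossible. This proves the first assertion.

The first paragraph also applies with $\mu=-\kappa'r$ for any $\kappa'\in(0,\kappa)$. Letting $\kappa'\to0$, we see that $s$ attains its minimum on $\overline{\Sigma_s}$, where $s=S(R)$.
\end{proof}

Thus the modification of $c$ is inactive. By Lemma \ref{boot}, $R$ and $H$ are smooth up to $\Sigma_s$, and
\begin{equation}\label{sbc}
s=S(r),\qquad s_r=M(r)\qquad\text{on }\Sigma_s .
\end{equation}

\subsection{The ellipticity cutoff}

\begin{lemma}\label{mach}
{\rm(i)} For each small $\eta$ there is $\eps(\eta)>0$ such that, for $\eps=\eps(\eta)$, we have $1-L^2\ge2\eps$ in $\overline\D$.

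{\rm(ii)} There is $a_0>0$, depending only on the data, with the following property. Let $\eps=\eps(\eta)$. Let $b=b(t)$ satisfy $\|b\|_{C^2}\le a_0$, and in the detached case let $b$ be constant for $t\ge0$. If $L+b$ attains its maximum over $\overline\D$ at a point with $\theta\notin\bigcup_{j\in J}I_j$, then $1-L^2\ge a_0$ at this point.
\end{lemma}

\begin{proof}
We treat both parts together, with $b=0$ in (i). Let $X$ be a maximum point of $L+b$. It suffices to reach a contradiction when $a=a(L(X))$ and $\|b\|_{C^2}$ are small. In (i) the smallness may depend on $\eta$, but not on $\eps$. In (ii) it must depend only on the data.

We have $L^2\ge1-a$ at $X$. Since $M$ and $MS'$ are bounded away from $1$ on $[\ur,\bar r]$, we may assume that
\begin{equation}\label{gap}
L\ge1/2,\qquad M\le(1-1/C)L,\qquad MS'\le(1-1/C)L^2\qquad\text{at }X.
\end{equation}
In particular, $X$ is not a corner, since $L=0$ or $L=M$ at the corners. Use an orthonormal basis $\mathbf e_1,\mathbf e_2$ with $Ds(X)=L\mathbf e_1$. At $X$,
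\begin{equation}\label{atX}
L_i=s_{1i},\qquad L_{ij}=s_{1ij}+s_{2i}s_{2j}/L,\qquad s_{11}+as_{22}+f=0 .
\end{equation}

{\it Case 1: $X\notin\Sigma_s$.} If $X$ is on a straight side, the normal derivatives of $L$ and $b$ vanish there. So in any case $s_{1i}=-b_i$ and $D^2L\le-D^2b$ at $X$. Differentiating \eqref{seq} in the direction $\mathbf e_1$ gives
\[
s_{111}+as_{122}+a's_{11}s_{22}+\frac{2(1-a)}Ls_{12}^2+\partial_1[f]=0,
\]
where $\partial_1[f]$ is the total derivative of $f(p,s,Ds)$. With \eqref{atX}, we obtain
\begin{equation}\label{bernstein}
C\|b\|_{C^2}\ge L_{11}+aL_{22}
=\frac{f+s_{11}}a\Big(\frac{f+s_{11}}L+a's_{11}\Big)+\frac{2a-1}Ls_{12}^2-\partial_1[f].
\end{equation}
In (i), $s_{11}=s_{12}=0$. Since $f_s\le0$, we have $\partial_1[f]\le|f_p|\le C(\eta)$. Also $f\ge(1+\frac{\gamma-1}2L^2)/\bar c$, so $f^2/L\ge1/C$. Thus \eqref{bernstein} gives $1/a\le C(\eta)$. In (ii), we have $L<1$, $a'=-2L$, and $g=0$ near $X$, so $|\partial_1[f]|\le C$. Since $f\ge1/\bar c$ and $|s_{1i}|\le|Db|$ is small, \eqref{bernstein} gives $1/a\le C$. Both conclusions fail for small $a$.

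{\it Case 2: $X\in\Sigma_s$.} By \eqref{sbc}, the vector $\mathbf N=S'e-Ds$ is normal to $\Sigma_s$. It points into $\D$, because $\mathbf N\cdot e=S'-M>0$. By \eqref{gap},
\[
\mathbf N\cdot\mathbf e_1=(MS'-L^2)/L\le-|\mathbf N|/C .
\]
Hence $\mathbf e_1$ points out of $\D$ and is uniformly transversal to the unit tangent $T$ of $\Sigma_s$. It is also uniformly transversal to $e$, since $e\cdot\mathbf e_1=M/L$. At the maximum we have $s_{11}\ge-|Db|$ and $|D^2s(T,\mathbf e_1)|\le|Db|$. Differentiating $s_r=M(r)$ along $\Sigma_s$ gives
\[
D^2s(T,e)=M'\,T\cdot e-r^{-1}(T\cdot e^\perp)(Ds\cdot e^\perp).
\]
This is bounded by $C$, because $|T\cdot e^\perp|=(S'-M)/|\mathbf N|$ and $|Ds\cdot e^\perp|\le|\mathbf N|$. Thus $|D^2s\,T|\le C$. Expanding $\mathbf e_2$ in the basis $(\mathbf e_1,T)$, we find that $s_{22}\ge-C$. Now \eqref{atX} gives $0\ge1/\bar c-|Db|-Ca$, a contradiction.
\end{proof}

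\section{Existence of Solutions of the Free Boundary Problem}

Fix $\eps=\eps(\eta)$. Then $A_\eps(Ds)=A(Ds)$ and $L<1$. By \eqref{leg} and \eqref{betap},
\begin{equation}\label{lip}
|DH|\le\bar r+\bar c,\qquad|\beta'|\le\bar c,\qquad|R'|\le C .
\end{equation}

\begin{lemma}\label{pin}
For $j\in J$, $\lambda_j\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_j\ge4\lambda>0$ along a sequence $\eta\to0$. In this proof the constants may depend on $\lambda$. Fix $M_0<1$ with $M<M_0$ on $[\ur,\bar r]$. Take a smooth function $\psi(r)$ with $|\psi'|\le M_0$, with $\psi'=-M_0$ for $r\le r_j-2\lambda$, and with $\psi'=M_0$ for $r\ge r_j-\lambda$. Consider the minimum of
\[
w=s+\psi(r)+C_1\eta^{-2}(\theta-\theta_j^\eta)^2\qquad\text{over }\overline\D\cap\{|\theta-\theta_j^\eta|\le\eta\}.
\]
If $C_1$ exceeds the oscillation of $s+\psi$, the minimum is not on the edge $|\theta-\theta_j^\eta|=\eta$. It is not on $\overline{\Sigma_s}$, where $w_r=M-M_0<0$. It is not at the wall corner, where $w_r=M_0>0$. It is not on $\Sigma_w$, where
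\[
w_n=M_0\cos\theta-2C_1\eta^{-2}r^{-1}(\theta-\theta_j^\eta)\sin\theta>0 .
\]
Since $w_\theta=0$ on $\Sigma_j$, we have $Dw=0$ and $D^2w\ge0$ at the minimum point. There $A:D^2s\ge-C\eta^{-2}$. On the other hand, $e^\perp\cdot Ae^\perp=1-s_r^2\ge1-M_0^2$ and $g\ge\lambda\eta^{-3}$, so $f\ge\eta^{-3}/C$. This contradicts \eqref{seq} for small $\eta$.
\end{proof}

\begin{proposition}\label{exist}
Problem {\rm3} has a solution. It satisfies \eqref{lip} and $h>0$. Both $H$ and $\Sigma_s$ are $C^\infty$ in $\overline\D\setminus\{p_2,p_3\}$.
\end{proposition}

\begin{proof}
By \eqref{lip}, the functions $R$ and the extended functions $H$ converge uniformly along a sequence $\eta\to0$. By Lemmas \ref{upper}, \ref{lower}, and \ref{pin}, the limit satisfies $\ur\le R\le W$, with $R=W$ exactly at $\theta_j$, $j\in J$. The sets $\overline\D\cap\{\theta\in I_j\}$ shrink to the points $p_j$.

Fix $b$ as in Lemma \ref{mach}(ii) with $0\le b<a_0/2$, whose zeros in $[t_2,t_3]$ are exactly the $t_j$, $j\in J$. If the maximum of $L+b$ is attained with $\theta\notin\bigcup I_j$, it is less than $1$. Otherwise it is at most $1+o(1)$. Hence
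\begin{equation}\label{ell}
L\le1-b(t)+o(1)\qquad\text{in }\overline\D\text{ as }\eta\to0 .
\end{equation}
Near each point of the limiting set $\D^*$, the equations are therefore uniformly elliptic, and $g=0$ for small $\eta$. The local estimate of Theorem \ref{lin} gives uniform $C^{1,\alpha}$ and $W^{2,2}$ bounds there. Thus the limit satisfies \eqref{Heq} and \eqref{H1}--\eqref{H3}. Its smoothness follows from interior regularity, even reflection across the straight sides, and Lemma \ref{boot}. At the common endpoint of $\Sigma_s$ and $\Sigma_3$, we apply that lemma after reflecting across $\Sigma_3$.
\end{proof}

\section{Return to the Physical Plane}

Let $H$ be given by Proposition \ref{exist}. It is not affine: otherwise \eqref{H2}--\eqref{H3} would force its gradient to equal both $(d,y_2)$ and $(d,y_3)$. Since $D\phi=-D^2H\,p$, (F1)--(F2) give $\phi>0$ in $\D$.

For $Y\in\R^2$, write $\xi=\uu-Y$ and
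\[
v(p)=H(p)-Y\cdot p .
\]
At a critical point of $v$, we have $v=\phi$. Extrema of $v$, and components of the sets $\{v>k\}$, are understood relative to the closed topological disc $\overline\D$. Two points of one component can be joined within it by an arc that lies in $\D$ except possibly for its endpoints. We record the following properties.

\begin{enumerate}
\item[(E1)] $v$ has no local extremum in $\D$. It has no positive local maximum on $\overline{\Sigma_s}\cap\D^*$, where $rv_r=v$.
\item[(E2)] The outer normal derivative of $v$ equals $\xi\cdot n$ on $\Sigma_w$ and $\xi_2$ on $\Sigma_3$. By Hopf's lemma, it is positive at a local maximum and negative at a local minimum on these sides.
\item[(E3)] In the detached case, $Dv(p_3)=\xi$.
\end{enumerate}

\subsection{Injectivity of the gradient}

\begin{lemma}\label{conv}
$H$ is strictly convex along $\Sigma_w$ and strictly concave along $\Sigma_3$.
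\end{lemma}

\begin{proof}
By (F4), it suffices to prove convexity and concavity.

{\it Step 1.} Suppose that $H_{\tau\tau}(X)<0$ at some $X\in\Sigma_w$. Let $Y=DH(X)$ and $k=v(X)\ge0$. Then $\xi\cdot n=0$, so $v$ has no local extremum on $\Sigma_w$. As $H_{n\tau}(X)=0$, the equation gives $H_{nn}(X)>0$. Thus, near $X$, we have $v<k$ along $\Sigma_w$ and $v>k$ along the inner normal.

The component of $\{v>k\}$ containing this normal segment has a maximum point $X'$. By (E1), $X'\in\{p_2,p_3\}\cup\Sigma_3$. An arc from $X$ to $X'$ on which $v\ge k$ cuts off from $\Sigma_s$ a part of $\overline\D$ in which $\min v<k$. This minimum can only lie on $\Sigma_3\cup\{p_3\}$, and then $X'\in\Sigma_3$. By (E2) at $X'$, we get $\xi_2>0$, which excludes a minimum on $\Sigma_3$. Since $\xi$ is parallel to $\tau$, we also get $v_\tau(p_3)>0$, which excludes a minimum at $p_3$. This is a contradiction.

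{\it Step 2.} Suppose that $H_{rr}(X)>0$ at some $X\in\Sigma_3$, and define $Y$ and $k$ as before. Now $\xi_2=0$, so $v$ has no local extremum on $\Sigma_3$. Near $X$, we have $v<k$ along the inner normal and $v>k$ in two sectors adjacent to $\Sigma_3$. These sectors lie in different components of $\{v>k\}$; otherwise a closed curve on which $v\ge k$ would enclose an interior minimum. By (E1) and Step 1, the maximum points of these two components are $p_2$ and $p_3$. In particular, $\xi_1=v_r(p_3)\ge0$.

Join $X$ to $p_2$ and $p_3$ within the two components. These arcs and $\Sigma_w$ bound a region in which $\min v<k$, and this minimum must lie on $\Sigma_w$. By (E2), $\xi_1\sin\theta_w=\xi\cdot n<0$, a contradiction.
\end{proof}

\begin{lemma}\label{inj}
$DH$ is a diffeomorphism of $\D$ onto a domain $\Omega\subset\Lambda$. For $Y\in\Omega$,
\begin{equation}\label{support}
Y\cdot e_\theta<\beta(\theta)\quad\text{for all }\theta\in[\theta_2,\theta_3],\qquad\quad
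0<\phi<\phi_j:=\varphi_1-\varphi_j\quad\text{for }j\in J.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1.} Let $X\in\D$, $Y=DH(X)$, and $k=v(X)=\phi(X)>0$. Let $p_Y=p_3$ in the attached case, and let $p_Y$ be the maximum point of $v$ on $\overline{\Sigma_3}$ in the detached case. By (E1) and Lemma \ref{conv}, every component of $\{v>k\}$ has its maximum at $p_2$ or $p_Y$.

By (F3), $v>k$ on $l\ge2$ short segments issuing from $X$, which alternate with segments on which $v<k$. As $v$ has no interior minimum, the former lie in distinct components of $\{v>k\}$. Hence $l=2$ and $\det D^2H(X)<0$. Moreover, $p_2$ and $p_Y$ lie in different components of $\{v>k\}$, and they are joined through $X$ by an arc $\Pi$ on which $v\ge k$.

{\it Step 2.} Suppose that also $DH(X')=Y$ with $X'\ne X$. The two local inverses of $DH$ define two branches of $\phi$ near $Y$, with the different gradients $-X$ and $-X'$. After moving $Y$ slightly and relabeling, we may assume that $v(X')>v(X)=k$. Step 1 applied to $X'$ then joins $p_2$ to $p_Y$ within $\{v>k\}$, a contradiction. Thus $DH$ is injective.

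{\it Step 3.} For $j\in J$, we have $\phi_j(Y)=v(p_j)>k$. The arc $\Pi$ meets every ray with $\theta\in[\theta_2,\theta_3]$, and at a common point $\beta(\theta)\ge H/r>Y\cdot e_\theta$. This proves \eqref{support}.

Finally, consider the minimum of $v$ over the part of $\overline\D$ between $\Pi$ and $\Sigma_w$. It is less than $k$. By Lemma \ref{conv}, it lies on $\Sigma_w$ or, in the detached case, at $p_3$. If it lies on $\Sigma_w$, then $\xi\cdot n<0$, and also $\xi\cdot\tau>0$. In the attached case the latter follows from $p_3\cdot\xi=\phi_3>0$, and in the detached case from (E3) and the convexity along $\Sigma_w$. If the minimum is at $p_3$, then $\xi_1\le0$ and $p_Y\in\Sigma_3$, so $\xi_2>0$ by (E2). In each case $\xi\in\Lambda$.
\end{proof}

\subsection{The shock and the sonic arcs}
By \eqref{betap}, the image of $\Sigma_s$ is the curve
\[
\shock:\quad Y(\theta)=\beta e+\beta'e^\perp,\qquad Y'(\theta)=(\beta+\beta'')e^\perp .
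\]
Hopf's lemma for $\phi$ shows that $D^2H\ne0$ on $\Sigma_s$, so $Y'\ne0$ by (F1). By \eqref{support}, the function $\theta'\mapsto\beta(\theta')-Y(\theta)\cdot e_{\theta'}$ has a minimum at $\theta'=\theta$. Therefore
\begin{equation}\label{curv}
\beta+\beta''>0 .
\end{equation}
Thus $\shock$ is a strictly convex arc with normal $e_\theta$, along which $Y_\tau$ increases. It lies in $\overline\Lambda$, and neither $Y_n$ nor $\xi_2$ has a minimum along it. Hence $\shock\subset\Lambda$.

\begin{lemma}\label{cluster}
For $j\in J$, the cluster set of $DH$ at $p_j$ is $K_j$.
\end{lemma}

\begin{proof}
By symmetry, we may take $j=2$. Denote the cluster set by $K$, and let $\B=\{|Y-p_2|<c_2\}$.

{\it Step 1.} The set $K$ is a connected compact subset of $\partial\Omega$. Since $L<1$, and by Lemma \ref{inj},
\[
K\subset\overline\B\cap\{Y_n\ge d,\ \phi_2\ge0\}.
\]
By Lemma \ref{conv} and \eqref{curv}, $DH$ has limits $Q_w,Q_s\in K$ at $p_2$ along $\Sigma_w$ and $\Sigma_s$. We have $\phi_2(Q_s)=0$. Since $H\le d^2+G(t)$ on $\overline{\Sigma_w}$, with equality at $p_2$, we also have
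\begin{equation}\label{Qw}
Q_w=(d,y)\qquad\text{with }y\le G'(t_2)<t_2 .
\end{equation}

{\it Step 2.} We show that $K\cap\B\subset\{Q_w,Q_s\}$. Consider
\[
w=\phi_2-\phi=H(p_2)-H(p)-DH(p)\cdot(p_2-p).
\]
As a function of $p$, it tends to $0$ at $p_2$. It is continuous and positive on $\D^*\cap\{\theta\le0\}$, by \eqref{support} in $\D$, by Lemma \ref{conv} on $\Sigma_w$, and by \eqref{curv} on $\Sigma_s$. As a function of $Y\in\Omega$, it has the bounded gradient $p-p_2$ and satisfies the linear equation \eqref{nondiv}.

Suppose that $Y^0\in K\cap\B$ differs from $Q_w$ and $Q_s$. Take $X^i\to p_2$ with $DH(X^i)\to Y^0$, and let $O_i$ be the largest open disc in $\Omega$ centered at $DH(X^i)$. Its radius tends to $0$, so $\sup_{O_i}w\to0$. The preimage of $O_i$ is connected and contains $X^i$. By the positivity of $w$ just noted, it shrinks to $p_2$. Since $Y^0\in\B$, the equation for $w$ is then uniformly elliptic in $O_i$ for large $i$.

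Let $Y$ tend along a radius of $O_i$ to a point of $\partial O_i\cap\partial\Omega$. Its preimage accumulates only at points of $\partial\D$ near $p_2$. For large $i$, these points cannot lie on $\Sigma_w$ or $\Sigma_s$, where $DH$ is close to $Q_w$ or $Q_s$. Hence $p\to p_2$, so that $w\to0$ and $D_Yw\to0$ along the radius. As $w>0$ in $O_i$, this contradicts Hopf's lemma.

{\it Step 3.} If $K$ is a point, then $Q_w=Q_s=P_0\in\overline\B$, and $K=K_2$. Otherwise $K$ has no isolated points, so $K\subset\partial\B$ by Step 2. By \eqref{Qw} and $Y_n\ge d$, $K$ is then an arc $\{p_2+c_2e_\omega:-\pi/2\le\omega\le\omega_0\}$ with $\omega_0>-\pi/2$. On this arc, $\phi_2$ is nonnegative and has a zero. By \eqref{phi2}, this forces state (2) to be supersonic at $P_0$ and $K$ to be the arc \eqref{arc}.
\end{proof}

\section{Proof of Main Theorem}

{\it Step 1. Existence.} The condition $\theta_w\in\Theta$ is necessary by Definition \ref{def}. Assume that it holds, and let $H$ and $\Omega$ be as in \S8.

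By Lemma \ref{conv}, $DH$ maps $\Sigma_w$ injectively onto a segment $\wedgeB$ of the wedge. In the detached case, it maps $\overline{\Sigma_3}$ injectively onto a segment $\sym=P_2P_3$ of the symmetry line. By \eqref{arc} and \eqref{curv}, the sets $K_j$ and $\shock$ form a graph over the $Y_\tau$--axis, which lies in $\Lambda$ except for its endpoints. Together these pieces form a Jordan curve, and by Lemma \ref{cluster} this curve is $\partial\Omega$. Since $\Omega$ is bounded, it is the interior of the curve. The cluster sets of $DH$ at distinct points of $\partial\D$ are disjoint. Hence the inverse map $p(Y)$ extends continuously to $\overline\Omega$, with $p=p_j$ on $K_j$.

Define $\varphi=\varphi_1-\phi$ in $\Omega$, $\varphi=\varphi_j$ in $\Delta_j$, and $\varphi=\min(\varphi_0,\varphi_1)$ in the rest of $\Lambda$. By \eqref{leg}, $D_\xi\phi=p$ in $\Omega$, and $\varphi$ is a subsonic solution of \eqref{pf} there. It matches $\varphi_j$ to first order on $K_j$. Let $\Gamma$ consist of $\overline\shock$ and the shock sides of the triangles $\Delta_j$. This is a convex $C^1$ arc, and the region behind it is
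\begin{equation}\label{Cset}
\C=\Lambda\cap\{Y\cdot e_\theta<\beta(\theta)\ \text{ for all }\theta\in[\theta_2,\theta_3]\}.
\end{equation}
In the $\xi$--plane, $\overline\C$ lies in the sector at $P_0$ spanned by $-\tau$ and $-e^\perp_{\theta_2}$. The $\xi_1$--components of these vectors are $-\sin\sigma$ and $-\sin(\sigma-\theta_2)$, both negative. So $\overline\C\setminus\{P_0\}\subset\{\xi_1<\xi_0\}$. Conditions \eqref{RH} hold on $\Gamma$ by \eqref{H2}, and the slip conditions hold because of the location of $\Sigma_w$ and $\Sigma_3$. By the divergence theorem, $\varphi$ solves Problem 2. It has all the properties in Definition \ref{def}, which proves (a).

{\it Step 2. Uniqueness and regularity.} A regular reflection solution is determined by its function $H$. Thus (b) follows from Propositions \ref{uniq} and \ref{transf}.

Except for its last assertion, (c) is contained in Proposition \ref{exist}, Lemma \ref{inj}, and \eqref{curv}. Let $K_2$ be an arc and let $Y\in\Omega$ be close to it. Then $|p|\le r_2$, so $c\le c_2$. The vector $p-p_2$ lies in the cone spanned by $\tau$ and $-e_{\theta_2}$, so \eqref{arc} gives $(Y-p_2)\cdot(p-p_2)\le-|p-p_2|/C$. Therefore
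\[
c_2^2\ge|Y-p|^2\ge|Y-p_2|^2+|p-p_2|/C ,
\]
and so $|p-p_2|\le C\dist(Y,K_2)$. The argument for $K_3$ is the same.

{\it Step 3. Stability.} Let $\theta_w^k\to\theta_w$ in $\Theta$. It suffices to find a convergent subsequence with the right limit, so we may assume that the solutions are all attached or all detached. The weak roots of \eqref{polar} depend continuously on $\theta_w$. The constants $\ur$ and $a_0$, and those in \eqref{lip} and in Step 4 of Lemma \ref{upper}, can be chosen independently of $k$. So can $\bar\theta$, if $\theta_w>\theta_w^a$. The solutions $H^k$ of Problem 3 inherit these estimates and \eqref{ell}. The proof of Proposition \ref{exist} then shows that a subsequence converges to a solution $H$ of Problem 3 for $\theta_w$.

One case needs a further remark, namely when the solutions are detached and $\theta_w=\theta_w^a$. In the limit we then have $y_3=y_*$ and $\theta_3=\theta_*<\sigma$. Since $P_3\in\overline{\C^k}$, we have $\beta^k(\theta)\ge\uu\cdot e_\theta$, and in the limit $\uu\cdot e_{\theta_*}=B(\theta_*)$. Hence $R(\theta_*)=W(\theta_*)$, and we take for $H$ the restriction of the limit to $\theta\le\theta_*$. Here $\Delta_3=\emptyset$, because $M^2=MS'\sin^2\theta_*<\sin^2\theta_*$ by \eqref{Gt}.

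By Proposition \ref{uniq}, $H$ corresponds to the solution $\varphi$ for $\theta_w$. Interior estimates give $DH^k\to DH$ in $C^1_{loc}(\D)$. So every compact subset of $\Omega$ lies in $\Omega^k$ for large $k$, and $\varphi^k\to\varphi$ in $C^1$ on it. The triangles $\Delta_j$ vary continuously. By \eqref{Cset}, each point of $\Lambda\setminus\overline\C$ lies outside $\overline{\C^k}$ for large $k$. Thus $(\varphi^k,D\varphi^k)\to(\varphi,D\varphi)$ almost everywhere. Since $|p|\le\bar r$ behind the reflected shock, the gradients are uniformly bounded on bounded sets, and dominated convergence applies.

Finally, let $\theta_w\to\pi/2$. Then $y_2\to-\infty$ and $y_3\to0$, so the solutions are detached and $\theta_2,\theta_3\to0$. As $\beta(\theta_2)=U(r_2)$ and $|\beta'|\le\bar c$, we have $\beta\to U(u_1)$ uniformly, and $\D$ shrinks to the point $\uu$. By \eqref{Cset}, $\C$ tends to the half-strip $\{u_1-U(u_1)<\xi_1<0,\ \xi_2>0\}$, and the velocity $\uu-p$ tends to zero uniformly in $\C$. The limit is the normal reflection. This proves (d). \qed

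\appendix
\section{Estimates for the Linear Problem}

Let $-\pi/2<\theta_-<0<\theta_+<\pi/2$, and let $R$ be a Lipschitz function on $[\theta_-,\theta_+]$ with $\ur\le R\le W-\delta$, where $\delta>0$. Let $\D=\{\theta_-<\theta<\theta_+,\ R<r<W\}$, with sides $\Sigma_s,\Sigma_w,\Sigma_2,\Sigma_3$ as in \S5. Let $A(p)$ be a measurable symmetric matrix with $\eps I\le A\le I$, and let $g(\theta)$ be smooth with $0\le g\le\bar g$. Consider the problem
\begin{equation}\label{linp}
A:\Big(D^2H+\frac gr\,e^\perp\otimes e^\perp\Big)=0\quad\text{in }\D,\qquad\text{with the boundary conditions \eqref{a2}}.
\end{equation}
Let $F$ solve $F''+F=g$ with $F(0)=F'(0)=0$. Then $u=H+rF(\theta)$ satisfies
\begin{equation}\label{hom}
A:D^2u=0,\qquad u-p\cdot Du=\phi .
\end{equation}

\begin{theorem}\label{lin}
Problem \eqref{linp} has a unique solution $H\in C^1(\overline\D)\cap W^{2,2}(\D)$. It satisfies $\phi\ge0$ and $\|H\|_{C^1}\le N$, where $N$ depends only on $d,\theta_\pm,\ur,\delta,\eps,\bar g$. Its $C^{1,\alpha}$ and $W^{2,2}$ norms are bounded, with $\alpha>0$ and the bound depending in addition on the Lipschitz constant of $R$.

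The last estimate is local. Near a point of $\overline\D$, it involves only the Lipschitz character of $\partial\D$, the ellipticity, $\sup g$, and the $C^1$ norm of $H$ in a neighborhood of that point.
\end{theorem}

\begin{proof}
In this proof, the constants have the dependence just stated.

{\it Step 1. Comparison.} Let $V=C_1-|p-\frac12\ur\,n|^{-2/\eps}$. The pole lies outside $\overline\D$ and inside the triangle formed by the lines of the three straight sides. For large $C_1$, we therefore have $V>0$, $A:D^2V\le-1/C$, and $V-rV_r\ge1$ in $\overline\D$, and the outer normal derivative of $V$ is at least $1/C$ on the straight sides.

Let $w\in C^1(\overline\D)\cap W^{2,2}(\D)$ satisfy $A:D^2w\ge0$ in $\D$ and $w\le rw_r$ on $\Sigma_s$, with nonpositive outer normal derivative on the straight sides. For $\lambda>0$, the function $w-\lambda V$ attains its maximum on $\partial\D$ by \cite[Theorem 9.1]{GT}. It cannot do so on an open straight side or at a wall corner. At a maximum on $\overline{\Sigma_s}$, we have $w-\lambda V\le r\partial_r(w-\lambda V)\le0$. Hence $w\le0$. This proves uniqueness, as well as the bounds
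\begin{equation}\label{sup}
X\cdot p\le H(p)\le CV(p)\qquad\text{for all }X\in\overline{\Sigma_w},\ p\in\overline\D .
\end{equation}

{\it Step 2. Existence for smooth data.} In Steps 2--4, we assume that $A$ and $R$ are smooth, that $A=I$ near the four corners, and that $R$ is constant near $\theta_\pm$. Add to $A$ a smooth skew-symmetric matrix, vanishing near the corners, such that the conormal on each side is parallel to the direction of differentiation in \eqref{a2}. Then \eqref{linp} has a weak formulation in $W^{1,2}(\D)$ that satisfies G\aa rding's inequality, so the Fredholm alternative applies.

Weak solutions are smooth up to the open sides. At the endpoints of $\Sigma_s$, they are $C^2$ by even reflection. At a wall corner, after subtraction of a linear function, they solve a homogeneous Neumann problem for the Poisson equation in an acute angle. They are thus of class $C^1\cap W^{2,2}$ there; see \cite[Chapter 4]{Gr}. Step 1 now gives uniqueness, and hence existence.

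{\it Step 3. The H\"older estimate.} We use the argument of Morrey and Nirenberg; cf.\ \cite[\S12.1--12.2]{GT}. The equation gives $|D^2H|^2\le-C\det D^2H+C$. Let $X\in\overline\D$, and let the discs $\B_\varrho(X)$, $\varrho\le2\varrho_0$, be small and meet only those sides whose closures contain $X$. Choose a pair $(w_1,w_2)$ as follows:
\begin{enumerate}
\item[(i)] if $X\in\overline{\Sigma_s}$, take $w_1=\phi$ and $w_2=DH\cdot e^\perp_{\theta(X)}$;
\item[(ii)] if $X\in\overline{\Sigma_w}$, take $w_1=H_n-d$ and $w_2=DH\cdot e^\perp_{\theta(X)}$;
\item[(iii)] if $X\in\Sigma_2\cup\Sigma_3$, take $w_1=DH\cdot e^\perp_{\theta(X)}$ and $w_2=H_n$;
\item[(iv)] if $X\in\D$, take $w_1=H_n-\mathrm{const}$ and $w_2=H_\tau$.
\end{enumerate}
In each case, the Jacobian of $(w_1,w_2)$ is $\det D^2H$ times a factor of fixed sign, whose modulus lies between two positive constants. In case (i) this factor is $-p\cdot e_{\theta(X)}$. The form $w_1\,dw_2$ vanishes along $\partial\D\cap\B_\varrho$. Moreover, $w_1$ has a zero on the closure of every arc of $\D\cap\partial\B_\varrho$; in case (iv) we choose the constant to achieve this. By Stokes' theorem, the function $E(\varrho)=\int_{\D\cap\B_\varrho}|D^2H|^2$ satisfies
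\[
E(\varrho)\le C\Big(\int_{\D\cap\partial\B_\varrho}|D^2H|\Big)^2+C\varrho^2\le C\varrho E'(\varrho)+C\varrho^2 .
\]
The same integration by parts with a cutoff function gives $E(\varrho_0)\le CQ^2$, where $Q=1+\|H\|_{C^1(\D\cap\B_{2\varrho_0})}$. Therefore $E(\varrho)\le CQ^2(\varrho/\varrho_0)^{2\alpha}$ for $\varrho\le\varrho_0$. A covering argument and Morrey's lemma give the local $C^{1,\alpha}$ and $W^{2,2}$ estimates.

A strip of width $\delta/C$ along $\Sigma_w$ does not meet $\Sigma_s$. In this strip the estimate is linear in $Q$ and independent of $R$. Interpolation in weighted norms, as in \cite[Theorem 12.4]{GT}, together with \eqref{sup}, thus bounds $|DH|$ on $\overline{\Sigma_w}$ independently of $R$.

{\it Step 4. The sign of $\phi$ and the gradient bound.} By \eqref{hom} and (F2), $\phi$ obeys the maximum principle. It vanishes on $\Sigma_s$, and $\phi_\theta=0$ on $\Sigma_2\cup\Sigma_3$. Hence its nonzero extreme values are attained on $\overline{\Sigma_w}$, and $|\phi|\le C$.

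Suppose that $\phi$ has a negative minimum at $X=(d,t)\in\overline{\Sigma_w}$. If $X$ is a wall corner or $t=0$, then $X\cdot DH(X)=|X|^2$, so $\phi(X)\ge0$ by \eqref{sup}. Otherwise $0=\phi_\tau=-tH_{\tau\tau}$ and $H_{n\tau}=0$ at $X$. Since $g\ge0$, the equation gives $H_{nn}\le0$, and so $\phi_n=-dH_{nn}\ge0$. This contradicts Hopf's lemma. Hence $\phi\ge0$.

Now $H_r=(H-\phi)/r$ is bounded in $\D$, and so $DH$ is bounded on all three straight sides. Suppose that $u_\tau$ has an extremum at a point of $\Sigma_s$, with tangent $T$. There $D^2u(T,\tau)=0$ and $D^2u(T,p)=-\partial_T\phi=0$, so $D^2u=0$ by (F1). By Hopf's lemma, $u_\tau$ is then constant. In any case, $u_\tau$ is bounded by its values on the straight sides. Together with the bound for $H_r$, this gives $\|H\|_{C^1}\le N$.

{\it Step 5. General data.} Approximate $A$ almost everywhere, preserving its local ellipticity bounds, and approximate $R$ uniformly, with bounded Lipschitz constants, by data as in Step 2. The estimates above are uniform, and the solutions converge along a subsequence to a solution of \eqref{linp} with the stated properties.
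\end{proof}

\begin{lemma}\label{boot}
Near a point of the Lipschitz curve $\Sigma_s$, let $H\in C^{1,\alpha}\cap W^{2,2}$ solve the equation in \eqref{linp}, where $A$ is a smooth positive definite function of $(p,H,DH)$. If $\phi=0$ and $\beta=U(R)$ on $\Sigma_s$, then $R$ and $H$ are $C^\infty$ near this point.
\end{lemma}

\begin{proof}
By \eqref{hom} and (F1), $D^2u$ is determined linearly by $D\phi=-D^2u\,p$. In particular, $Du_\tau=\mathsf Q\,D\phi$, where the matrix $\mathsf Q$ is a smooth function of $(p,A)$. The equation $\operatorname{curl}(\mathsf Q\,D\phi)=0$ has divergence form. It is uniformly elliptic, because the Jacobian of $(\phi,u_\tau)$ is $-p_n\det D^2u\ge|D\phi|^2/C$.

Suppose that $H\in C^{k,\alpha}$ with $k\ge1$. Then $\mathsf Q\in C^{k-1,\alpha}$, and $R\in C^{k,\alpha}$ by \eqref{betap} and $U'>0$. The Schauder theory for the Dirichlet problem gives $\phi\in C^{k,\alpha}$ up to $\Sigma_s$; see \cite[\S8.11]{GT} for $k=1$ and \cite[\S6.4]{GT} for $k\ge2$. Hence $H\in C^{k+1,\alpha}$, and the lemma follows by induction.
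\end{proof}

\end{document}
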